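\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The Benjamin-Ono equation without decay]{Global well-posedness of the Benjamin-Ono equation without decay, for $s>-1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $s>-1/2$ the Benjamin-Ono equation has a global flow on the space of all real data whose \emph{linear} evolution stays in the uniformly local Sobolev space $H^s_{\ul}(\R)$, and that it is well-posed on the closure of the smooth bounded functions in this space. Neither the space nor the range of $s$ can be enlarged. For arbitrary data in $H^s_{\ul}$ the solution still exists at almost every time and depends continuously on the data, but it may blow up, even for small bounded data. The main new ingredient is a phase space estimate for the resolvent in G\'erard's explicit formula.
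\end{abstract}

\maketitle

\section{Introduction}

We consider the Cauchy problem for the Benjamin-Ono equation
\begin{equation}\label{bo}
u_t=Hu_{xx}-2uu_x;\qquad u(0,x)=u_0(x),
\end{equation}
for a real-valued function $u$ on $\R\times\R$. Here $H=-i\operatorname{sgn}D$ is the Hilbert transform and $D=-i\partial_x$. (The substitution $u\mapsto 2u(-t,x)$ gives the normalization of \cite{tao}.) The data will lie in the uniformly local Sobolev space $H^s_{\ul}$, with norm
$$\|f\|_{H^s_{\ul}}:=\sup_{x_0\in\R}\|\chi(\cdot-x_0)f\|_{H^s(\R)},$$
where $\chi$ is an even bump function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Thus we assume neither decay nor periodicity.

The equation describes long internal waves in a deep fluid \cite{benjamin}. Real data in $H^\infty=\bigcap_s H^s(\R)$ have unique global solutions in $C(\R;H^\infty)$ \cite{abfs}, and we write $S(t)$ for the solution operator. Tao \cite{tao} proved global well-posedness in $H^s(\R)$ for $s\ge1$ by means of a gauge transformation. Burq and Planchon \cite{bp} lowered this to $s>1/4$, and Ionescu and Kenig \cite{ik} to $s\ge0$. The full subcritical range $s>-1/2$ was reached on the circle by G\'erard, Kappeler and Topalov \cite{gkt} (see \cite{gt} for a logarithmic refinement), and on the line by Killip, Laurens and Vi\c{s}an \cite{klv}.

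These results rest on conserved quantities which are infinite for general bounded data, and much less is known for such data. There are local theories for classes of bounded or quasi-periodic functions, for instance \cite{jockel}, \cite{schippa}; see also \cite{zhao} for uniformly local spaces adapted to a dispersion relation. The closest result to ours is the recent theorem of Wang \cite{wang}, who constructs global solutions in $C(\R;C^3_b)$ for all data in $W^{6,\infty}$, and a global flow on the space $C_b^\infty$ of smooth functions with bounded derivatives. There is thus a gap of more than six derivatives between the theories with and without decay. The purpose of this paper is to close it.

There is one obvious obstruction. The linear propagator $E(t):=e^{itD|D|}$ is not bounded on $H^s_{\ul}$, because waves of different frequencies that start far apart can meet at one point. We shall show that it is the only obstruction. Let $Z^s$ be the Fr\'echet space of real $f\in H^s_{\ul}$ for which
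$$\|f\|_{Z^s_T}:=\sup_{|t|\le T}\|E(t)f\|_{H^s_{\ul}}<\infty\quad\text{for all }T>0.$$
Put $P_{\le N}:=\chi(D/N)$ and $P_{>N}:=1-P_{\le N}$, and let $Z^s_0$ be the subspace on which $P_{>N}f\to0$ in $Z^s$. This is the closure of $C_b^\infty$ in $Z^s$. We write $f_n\wto f$ in $Z^s$ (or in $H^s_{\ul}$) if $f_n$ is bounded in that space and converges to $f$ in the sense of distributions.

\begin{theorem}\label{main}
Let $s>-1/2$. The operators $S(t)$ have a unique extension from $H^\infty$ to $Z^s$ such that $u_{0,n}\wto u_0$ in $Z^s$ implies $S(t)u_{0,n}\wto S(t)u_0$ in $Z^s$. They form a group, and
\begin{equation}\label{persist}
\sup_{|t|\le T}\|S(t)u_0\|_{Z^s_T}\le C\big(s,T,\|u_0\|_{Z^s_{2T}}\big).
\end{equation}
The solution map is continuous from $Z^s_0$ to $C(\R;Z^s_0)$. For $u_0\in Z^0_0$, the function $S(t)u_0$ solves \eqref{bo} in the sense of distributions. Finally, if $u_0,\tilde u_0\in Z^s$ have $Z^s_T$ norm at most $M$, then
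\begin{equation}\label{lip}
\sup_{|t|\le T}\|P_{\le N}(S(t)u_0-S(t)\tilde u_0)\|_{L^\infty}\le C(s,T,N,M)\|u_0-\tilde u_0\|_{Z^s_T}.
\end{equation}
\end{theorem}

\begin{corollary}\label{examples}
Let $s>-1/2$. The solution map is continuous into $C(\R;H^s_{\ul})$ from each of the following spaces of real data, and from any finite sum of them:
\begin{itemize}
\item[(a)] $H^s(\R)$, and $H^s(\R/\ell\Z)$ for any period $\ell$;
\item[(b)] $H^q_{\ul}$, if $s<q-\frac12$;
\item[(c)] $L^p(\R)$, if $s<-|\frac12-\frac1p|$.
\end{itemize}
On the spaces in {\rm(a)} it coincides with the flows of \cite{klv}, \cite{gkt}.
\end{corollary}

In particular every $q>0$ and every $1<p<\infty$ is allowed. The range $s>-1/2$ is sharp, since continuity fails for periodic data when $s\le-1/2$ \cite{gkt}, \cite{gt}. The space $Z^s$ is also the largest possible, because the underlying a priori estimate works in both directions.

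\begin{theorem}\label{twosided}
Let $s>-1/2$ and $|t|\le T$, and let $u$ be an $H^\infty$ solution of \eqref{bo} with $\|u_0\|_{H^s_{\ul}}\le M$. If one of the two norms
$$\|u(t)\|_{H^s_{\ul}},\qquad \|E(t)u_0\|_{H^s_{\ul}}$$
is at most $M$, then the other is at most $C(s,T,M)$.
\end{theorem}

Consequently $Z^s$ consists exactly of the distributional limits of $H^\infty$ data whose solutions are bounded in $H^s_{\ul}$, locally uniformly in time.

One would still like to solve \eqref{bo} for \emph{all} data in $H^s_{\ul}$. This is possible if one discards a null set of times. Let $J_nf:=P_{\le n}(\chi(x/n)f)$, which is a Schwartz function.

\begin{theorem}\label{alldata}
Let $s>-1/2$ and let $u_0\in H^s_{\ul}$ be real. Then $S(t)u_0:=\lim_n S(t)J_nu_0$ exists in the sense of distributions for almost every $t$. For every $\varphi\in C_c^\infty(\R)$:
\begin{itemize}
\item[(i)] $\la S(t)u_0,\varphi\ra$ is locally integrable in $t$, and $\frac1\tau\int_{-\tau}^\tau|\la S(t)u_0-u_0,\varphi\ra|\,dt\to0$ as $\tau\downarrow0$;
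\item[(ii)] if $u_{0,n}\wto u_0$ in $H^s_{\ul}$, then $\la S(t)u_{0,n},\varphi\ra\to\la S(t)u_0,\varphi\ra$ in $L^1_{\rm loc}(dt)$.
\end{itemize}
For any given $t$, the sequence $S(t)J_nu_0$ is bounded in $H^s_{\ul}$ if and only if $E(t)u_0\in H^s_{\ul}$, and in that case the limit exists and lies in $H^s_{\ul}$.
\end{theorem}

The exceptional times do occur.

\begin{theorem}\label{blowup}
Let $u_0=\eps\cos(x^2/4)$ with $\eps\ne0$ real. Then $u(t)=S(t)u_0$ lies in $L^2_{\ul}$ for all $t\ne\pm1$, but
$$\int_\R\frac{u(t,x)}{1+x^2}\,dx\to-\infty\quad\text{as }t\to1.$$
\end{theorem}

So this solution becomes unbounded in every $H^q_{\ul}$, however negative $q$ is. In particular there is no global theory with values in these spaces at the endpoints $q=0$ and $p=\infty$ of Corollary \ref{examples}. The focusing of chirps is the classical mechanism of dispersive blow-up (see \cite{bpss}). The divergence of a \emph{low} frequency average is a nonlinear effect.

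Our starting point is G\'erard's explicit formula \cite{gerard} (extended to $L^2$ data in \cite{chen}), together with the unitary conjugation used to prove it. The idea of localizing the Lax operator with reproducing kernels of the Hardy space, and of recovering $u$ from the result, appears for smooth data on long circles in \cite{wang}. Comparisons between Sobolev norms and powers of the Lax operator are used in \cite{gkt}, \cite{gt}, \cite{klv}. We pass from a weak Lipschitz bound to continuity by frequency envelopes, as in \cite{tao}. The new step is Proposition \ref{resolvent}. It supplies a weight on phase space for which the resolvent in the explicit formula is a convergent Neumann series at every subcritical regularity, with a first term controlled by the linear solution.

\section{Notation}

Fix $s>-1/2$, an exponent $\sigma$ with $\max(0,-s)<\sigma<1/2$, and $T\ge1$. Unless stated otherwise, $|t|\le T$. Implicit constants may depend on $s,\sigma,T$ and on the weight $\omega$ below; further dependence is shown by subscripts. We write $\la x\ra=(1+|x|^2)^{1/2}$, $\la f,g\ra=\int f\bar g$, and $\|f\|=\|f\|_{L^2}$.

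An element of $H^s_{\ul}$ can be paired with any function whose derivatives of all orders are $O(\la x\ra^{-2})$. If $\varphi$ is Schwartz then $E(t)\varphi$ is such a function, so $E(t)$ is defined on $H^s_{\ul}$ by duality.

Let $\Pi$ be the projection to non-negative frequencies, and put $L^2_+=\Pi L^2$, $H^q_+=\Pi H^q$. With $\psi=1_{(0,\infty)}(1-\chi)$ we set $P_+=\psi(D)$ and $Q=\psi(D+2)$, so that $Q\Pi=\Pi$.

Let $\gamma$ be a fixed real Gaussian, and define the windowed Fourier transform
$$Vf(x,\xi):=\int f(x')\gamma(x'-x)e^{-ix'\xi}\,dx'.$$
A \emph{weight} is a positive continuous function on $\R^2$ with $w(Y+Y')\le C\la Y'\ra^dw(Y)$ for some $C,d$. We put
$$\|f\|_w:=\|wVf\|_{L^2(\R^2)},\qquad \|f\|_{w,\ul}:=\sup_x\|w(x,\cdot)Vf(x,\cdot)\|_{L^2(\R)}.$$
The first norm defines a modulation space $\cM_w$, in which Schwartz functions are dense and whose dual is $\cM_{1/w}$ \cite[Chapter 11]{grochenig}. If $w=w(\xi)$ then $\|f\|_w\sim\|w(D)f\|$. Also $\|f\|_{\la\xi\ra^s,\ul}\sim\|f\|_{H^s_{\ul}}$. We write $w^{(t)}(x,\xi):=w(x-2t\xi,\xi)$.

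\begin{lemma}\label{stft}
The following hold, with constants depending on the weights only through $C$ and $d$.
\begin{itemize}
\item[(i)] Let $\mu$ be a weight depending only on $x$ (resp.\ only on $\xi$), and suppose $|b^{(j)}|\lesssim_j\mu$ for all $j\ge0$. Then the operator $b=b(x)$ (resp.\ $b(D)$) obeys $\|bf\|_w\lesssim\|f\|_{\mu w}$ and $\|bf\|_{w,\ul}\lesssim\|f\|_{\mu w,\ul}$.
\item[(ii)] $\|e^{itD^2}f\|_w\sim\|f\|_{w^{(t)}}$.
\item[(iii)] With $\Lambda(x,\zeta):=\int w_1(x,\xi)^2\,w_2(x,\xi-\zeta)^{-2}\,d\xi$, we have
$$\|vf\|_{w_1}^2\lesssim\int\Big(\int|Vv(x,\zeta)|^2\Lambda(x,\zeta)\,d\zeta\Big)\,\|w_2(x,\cdot)Vf(x,\cdot)\|_{L^2}^2\,dx.$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $V'$ be the transform with another Schwartz window $\gamma'$. By \cite[Lemma 11.3.3]{grochenig},
\begin{equation}\label{window}
|V'f|\lesssim_d|Vf|*\la\cdot\ra^{-d}\quad\text{for every }d,
\end{equation}
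uniformly for $\gamma'$ in a bounded set of Schwartz functions. For fixed $\gamma'\neq0$ the roles of $V$ and $V'$ may be exchanged. For (i), note that $V(bf)(x,\xi)=V'f(x,\xi)$ with $\gamma'=b(x+\cdot)\gamma$ (resp.\ $b(\xi-D)\gamma$), and that $\gamma'/\mu(x,\xi)$ stays in a bounded set. For (ii), note that $|V(e^{itD^2}f)(x-2t\xi,\xi)|=|V'f(x,\xi)|$ with $\gamma'=e^{itD^2}\gamma$. For (iii), take $\gamma'=\gamma^2$. Then $2\pi V'(vf)(x,\cdot)=Vv(x,\cdot)*Vf(x,\cdot)$, and we apply Cauchy-Schwarz to the convolution.
\end{proof}

In case (i) we say that $b$ has \emph{order} $\mu$. For example, put $\theta(\xi):=\la\min(\xi,0)\ra^{-1}$. Then $P_+$ and $Q$ have order $\theta$, while $1-P_+$ has order $\theta(-\xi)$. The operators $J_n$ are bounded uniformly in $n$ for all of the above norms. By density they converge strongly to the identity on each $\cM_w$. We use (iii) and density to define $vf$ when both factors are rough.

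If $f_n\wto0$ in $H^s_{\ul}$ then $Vf_n\to0$ pointwise, and hence for $q<s$
\begin{equation}\label{rellich}
\|\la\xi\ra^qVf_n(x,\xi)\|_{L^2_\xi}\to0\quad\text{for each $x$, boundedly in $x$ and $n$.}
\end{equation}

\section{Frequency envelopes and the Lax operator}

By a \emph{frequency envelope} we mean a function
\begin{equation}\label{envelope}
c(\xi)=\Big(1+\sum_j\frac{\xi^2}{\xi^2+N_j^2}\Big)^{1/2},\qquad N_j\ge2^j,
\end{equation}
where the sum may be empty. It is even, non-decreasing in $|\xi|$, subadditive, and $O(\la\xi\ra)$. We call $\omega(\xi)=\la\xi\ra^qc(\xi)$ \emph{admissible} if $q\ge-\sigma$. In that case $m:=\la\xi\ra^\sigma\omega$ obeys
\begin{equation}\label{submult}
m\ge1,\qquad m(\xi+\eta)\lesssim m(\xi)m(\eta).
\end{equation}

For real $v\in H^\infty$, the Lax operator $L_vf:=Df-\Pi(vf)$ is self-adjoint on $L^2_+$, and the domain of $L_v^j$ is $H^j_+$. For $k\ge2$ put $n_k(v):=\|v\|_{(k+|\xi|)^{-\sigma},\ul}$.

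\begin{lemma}\label{lax}
{\rm(a)} There is $\eps_0>0$ such that $n_k(v)\le\eps_0k^{1/2-\sigma}$ implies
$$\tfrac12(D+k)\le L_v+k\le2(D+k).$$

{\rm(b)} Let $\omega=\la\xi\ra^qc$ be admissible and $\|v\|_{H^q_{\ul}}\le M$. If $k$ is large depending on $M$, then $L_v+k\ge1$, and for $f\in H^\infty_+$ and $-\frac12\le\beta\le q+1$,
$$\|(L_v+k)^\beta f\|\sim_{M,k}\|f\|_{H^\beta},\qquad \|\omega(L_v+k)f\|\sim_{M,k}\|f\|_\omega.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{stft}(iii) with $w_1=1/w_2=(k+|\xi|)^{-1/2}$. Then
$$\Lambda\lesssim\frac{\log(2+|\zeta|/k)}{k+|\zeta|}\lesssim k^{2\sigma-1}(k+|\zeta|)^{-2\sigma}.$$
Hence $|\la vf,f\ra|\lesssim k^{\sigma-1/2}n_k(v)\la(D+k)f,f\ra$ for $f\in H^1_+$, which gives (a).

Since $n_k(v)\lesssim M$, part (a) applies for large $k$. The Heinz inequality then gives the first claim of (b) for $|\beta|\le\frac12$. Put $\delta=\frac14-\frac\sigma2$. The usual Sobolev product estimate, applied on unit intervals, gives
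$$\|vf\|_{H^\beta}\lesssim M\|f\|_{H^{\beta+1-\delta}}\qquad(-\tfrac12\le\beta\le q).$$
By interpolation, $\|f\|_{H^{\beta+1}}\sim_{M,k}\|(L_v+k)f\|_{H^\beta}+\|f\|$. So the claim for $\beta\le q$ implies the claim for $\beta+1$, and induction covers the whole range.

For the last claim, the spectral theorem shows that any self-adjoint $A\ge1$ obeys
$$\big\|A^{q+1}(A^2+N^2)^{-1/2}f\big\|^2=\inf_{f=f_0+f_1}\big(\|A^qf_0\|^2+N^{-2}\|A^{q+1}f_1\|^2\big).$$
The right-hand sides for $A=L_v+k$ and for $A=D+1$ are comparable, uniformly in $N$. Now set $N=N_j$ and sum in $j$.
\end{proof}

\section{The explicit formula, and a resolvent estimate}

Throughout, $z=x_0+iy$ with $y>0$, and elements of $L^2_+$ are identified with their holomorphic extensions. Let $X^*$ be the adjoint of multiplication by $x$ on $L^2_+$, and let $I_+f:=\hat f(0+)$, where $\hat f(\xi)=\int fe^{-ix\xi}\,dx$. For $f\in L^2$ one has
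\begin{equation}\label{xstar}
(X^*-z)^{-1}\Pi f=\Pi\frac{f}{x-z}=\frac{\Pi f-\Pi f(z)}{x-z},\qquad \frac1{2\pi i}I_+\Pi\frac f{x-z}=\Pi f(z).
\end{equation}
We write $X^*-2tL_v$ for the operator $f\mapsto e^{-itD^2}X^*e^{itD^2}f+2t\Pi(vf)$.

\begin{theorem}[G\'erard {\cite[Theorem 4 and Section 3]{gerard}}]\label{ger}
Let $u$ be an $H^\infty$ solution and $t\in\R$. There is a unitary operator $U$ on $L^2_+$ such that\footnote{Our $U$ is $U(t)e^{itL_{u_0}^2}$ in the notation of \cite{gerard}, where $X^*$ is called $G$.}
$$U^*L_{u(t)}U=L_{u_0},\qquad U^*\Pi u(t)=\Pi u_0,\qquad U^*X^*U=X^*-2tL_{u_0}.$$
Moreover $\Pi u(t,z)=\frac1{2\pi i}I_+\big[(X^*-2tL_{u_0}-z)^{-1}\Pi u_0\big]$.
\end{theorem}

For such a solution we set
$$G:=\Pi\frac{u(t)}{x-z},\qquad g:=U^*G=(X^*-2tL_{u_0}-z)^{-1}\Pi u_0,\qquad h(t,z):=2\Re\Pi u(t,z).$$
Thus $h(t,\cdot)$ is the Poisson integral of $u(t)$. Both $G$ and $g$ lie in $H^\infty_+$, because $U$ intertwines the Lax operators. By Theorem \ref{ger} and \eqref{xstar},
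\begin{align}
\|F(L_{u(t)})G\|&=\|F(L_{u_0})g\|\quad\text{for every Borel function $F$},\label{spectral}\\
u(t)&=h(t,z)+2\Re\big((x-z)G\big).\label{recover}
\end{align}
We next express $g$ and $h$ through the data. Put
$$R:=e^{-itD^2}(x-z)^{-1}e^{itD^2},\qquad \phi(x):=\frac1{2\pi}\int_0^\infty e^{i(x-\bar z)\xi-it\xi^2}\,d\xi.$$
By \eqref{xstar} we have $\Pi R=\Pi R\Pi=\Pi RQ$ and $\frac1{2\pi i}I_+\Pi Rf=\la f,\phi\ra$. Therefore
\begin{align}
g+Kg&=g_0,& Kf&:=2t\,\Pi R(u_0f),\quad g_0:=\Pi RQu_0,\label{geq}\\
h&=h_0-4t\Re\la g,Q(\phi u_0)\ra,& h_0&:=\la u_0,2\Re\phi\ra.\label{heq}
\end{align}
Our aim is to make sense of these two equations for rough data without decay.

For the rest of this section let $\omega=\la\xi\ra^{-\sigma}m$ be admissible, and let $y\ge3T$. We assume $t\ne0$, the case $t=0$ being trivial. Define
$$r:=|x-z|,\qquad \rho:=r^{(t)}=|x-2t\xi-z|,\qquad \kappa:=\frac{y}{2|t|}\ge1,$$
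$$w_0:=\kappa^{-\sigma}(\rho/r)^\sigma,\qquad w:=m\,(w_0+\la\xi\ra^{-\sigma}),\qquad \nu:=y^{-\sigma}r^{\sigma-1}.$$
All these functions of $(x,\xi)$ are weights, with constants independent of $t$ and $z$. Note that $w\ge\omega$, and that $\nu\in L^2(dx)$ since $\sigma<1/2$. We measure the data by
$$\cN(v)=\cN_{t,z}(v):=\|v\|_{\omega(\nu+\theta\nu^{(t)})}.$$
The next lemma identifies this norm. As elsewhere, the implicit constants are independent of $y$ unless $y$ appears as a subscript.

\begin{lemma}\label{linear}
For real $v\in H^{-\sigma}_{\ul}$ we have
\begin{align}
\cN(v)&\sim\|v\|_{\omega\nu}+\|P_+E(t)v\|_{\omega\nu},\label{n1}\\
\sup_{x_0}\cN(v)&\sim_y\|v\|_{\omega,\ul}+\|E(t)v\|_{\omega,\ul}.\label{n2}
\end{align}
If $\omega=\la\xi\ra^{-\sigma}$ and $0<\delta<\min(\frac12-\sigma,s+\sigma)$, then uniformly in $0<\tau\le T$,
\begin{equation}\label{n3}
\frac1\tau\int_{-\tau}^\tau\cN_{t,z}(v)^2\,dt\lesssim_y\|v\|^2_{\la\xi\ra^{\delta-\sigma}\la x-x_0\ra^{-1/2-\delta}}\lesssim_\delta\|v\|_{H^s_{\ul}}^2.
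\end{equation}
\end{lemma}

\begin{proof}
Since $P_+E(t)=e^{itD^2}P_+$, the last term of \eqref{n1} is comparable to $\|P_+v\|_{\omega\nu^{(t)}}$. This is $O(\cN(v))$ because $P_+$ has order $\theta$. Conversely, $\theta(\xi)\theta(-\xi)\nu^{(t)}=\la\xi\ra^{-1}\nu^{(t)}\lesssim\nu$, so that $\|(1-P_+)v\|_{\omega\theta\nu^{(t)}}\lesssim\|v\|_{\omega\nu}$. This proves \eqref{n1}.

By \eqref{window} and the square integrability of $\nu$, we have $\sup_{x_0}\|f\|_{\omega\nu}\sim_y\|f\|_{\omega,\ul}$. Moreover $E(t)v=2\Re P_+E(t)v+P_{\le1}E(t)v$, and $P_{\le1}E(t)$ has an integrable kernel. This gives \eqref{n2}.

For \eqref{n3} we may take $x_0=0$. The average of $\la x-2t\xi\ra^{2\sigma-2}$ over $|t|\le\tau$ is $O(\la x\ra^{2\sigma-2})$ when $|x|\ge4\tau|\xi|$, and is $O(\la\tau\xi\ra^{-1})$ otherwise. In both cases it is $O(\la\xi\ra^{2\delta}\la x\ra^{-1-2\delta})$.
\end{proof}

\begin{proposition}\label{resolvent}
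Let $u_0$ be real with $\|u_0\|_{\omega,\ul}<\infty$, and put $\alpha(x):=\|\omega Vu_0(x,\cdot)\|_{L^2}$. Then
\begin{equation}\label{kbound}
\|Kf\|_w\lesssim\kappa^{\sigma-1/2}\|\alpha\,wVf\|_{L^2(\R^2)}\le\kappa^{\sigma-1/2}\|u_0\|_{\omega,\ul}\|f\|_w,
\end{equation}
and
\begin{equation}\label{source}
\|g_0\|_w\lesssim\cN(u_0),\qquad\|Q(\phi u_0)\|_{1/w}\lesssim\kappa^{2\sigma}\cN(u_0),\qquad|h_0|\lesssim_y\cN(u_0).
\end{equation}
\end{proposition}

\begin{proof}
We first check that $\Pi$ is bounded on $\cM_w$. The point is that $w(x,0)\sim1$, so that $\la\xi\ra^{-d}\lesssim w\lesssim\la\xi\ra^d$ for some $d$. Now $P_+$ has order $1$, while $\Pi-P_+$ is a bounded multiplier with compact support and so maps $H^{-d}$ to $H^d$. Combining this with Lemma \ref{stft}(i), (ii), we obtain
\begin{equation}\label{rbound}
\|\Pi Rf\|_w\lesssim\|f\|_{w/\rho}.
\end{equation}

To prove \eqref{kbound}, fix $x$ and set $a:=(x-z)/2t$. Then
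$$|a|\ge|\Im a|=\kappa,\qquad\rho=2|t|\,|\xi-a|,\qquad w_0(\xi)=(\kappa|a|)^{-\sigma}|\xi-a|^\sigma\ge|a|^{-\sigma}.$$
We apply \eqref{rbound} and Lemma \ref{stft}(iii), with $w_1=2|t|w/\rho$ and $w_2=w\ge mw_0$. In view of \eqref{submult}, it suffices to show that
\begin{equation}\label{key}
\int\frac{w_0(\xi)^2+\la\xi\ra^{-2\sigma}}{|\xi-a|^2\,w_0(\xi-\zeta)^2}\,d\xi\lesssim\kappa^{2\sigma-1}\la\zeta\ra^{-2\sigma}.
\end{equation}
After a translation in $\xi$, the contribution of $w_0(\xi)^2$ is comparable to
$$\int(\kappa+|\xi|)^{2\sigma-2}(\kappa+|\xi-\zeta|)^{-2\sigma}\,d\xi.$$
The region $|\xi-\zeta|\ge|\zeta|/2$ gives $O(\kappa^{2\sigma-1}(\kappa+|\zeta|)^{-2\sigma})$, and its complement gives $O((\kappa+|\zeta|)^{-1})$. Both are acceptable.

When $|\xi|\ge|a|/2$ we have $\la\xi\ra^{-\sigma}\lesssim w_0(\xi)$. So it only remains to treat the term $\la\xi\ra^{-2\sigma}$ on $|\xi|<|a|/2$. There $|\xi-a|\sim|a|$, and
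$$w_0(\xi-\zeta)\gtrsim|a|^{-2\sigma}\la\zeta\ra^\sigma.$$
Indeed, this follows from $w_0\ge|a|^{-\sigma}$ if $|\zeta|\le3|a|$, and from $|\xi-\zeta-a|\ge|\zeta|/2$ otherwise. The contribution is therefore at most a constant times
$$|a|^{-2}\,|a|^{4\sigma}\la\zeta\ra^{-2\sigma}\,|a|^{1-2\sigma}\le\kappa^{2\sigma-1}\la\zeta\ra^{-2\sigma}.$$
This proves \eqref{key}, and hence \eqref{kbound}.

We turn to \eqref{source}. Since $2|t|\la\xi\ra\le y+\rho+r\lesssim\max(\rho,r)$, we have
$$\kappa^{-\sigma}\lesssim y^{-\sigma}\la\xi\ra^{-\sigma}\max(\rho,r)^\sigma.$$
Since $2\sigma<1$, we also have $\max(\rho,r)^\sigma\rho^{\sigma-1}r^{-\sigma}\le\rho^{\sigma-1}+r^{\sigma-1}$, and the same with $\rho$ and $r$ exchanged. Hence
\begin{equation}\label{pointwise}
\frac{w_0}\rho+\frac{\kappa^{-2\sigma}}{rw_0}\lesssim\la\xi\ra^{-\sigma}(\nu+\nu^{(t)}).
\end{equation}
As $1/\rho\le\nu^{(t)}$, it follows that $w/\rho\lesssim\omega(\nu+\nu^{(t)})$. The bound on $g_0$ now follows from \eqref{rbound}, because $Q$ has order $\theta$.

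One integration by parts shows that $\phi$ has order $1/r$. So $\|Q(\phi u_0)\|_{1/w}\lesssim\|u_0\|_{\theta/(rw_0)}$, and \eqref{pointwise} gives the second bound. Two integrations by parts show that $\Re\phi$ and all its derivatives are $O_y(r^{-2})$. Thus $\|\Re\phi\|_{1/(\omega\nu)}\lesssim_y1$, which gives the third.
\end{proof}

Suppose that $\|u_0\|_{\omega,\ul}\le M$. By \eqref{kbound} there is $y_0=y_0(M)\ge3T$ such that $K$ has norm at most $1/2$ on $\cM_w$ whenever $y\ge y_0$. If also $\cN(u_0)<\infty$, we may \emph{define} $g\in\cM_w$ by \eqref{geq} and $h$ by \eqref{heq}. Then
\begin{equation}\label{ghbound}
\|g\|_w\lesssim\cN(u_0),\qquad|h-h_0|\lesssim_y|t|^{1-2\sigma}\cN(u_0)^2.
\end{equation}
For $u_0\in H^\infty$ these are the same $g$ and $h$ as before, since $H^\infty\subset\cM_w$.

\section{A priori bounds}

We now prove Theorem \ref{twosided}, in a form that includes frequency envelopes.

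\begin{theorem}\label{apriori}
Let $\omega=\la\xi\ra^qc$ be admissible, and let $u$ be an $H^\infty$ solution with $\|u_0\|_{\omega,\ul}\le M$. If one of $\|u(t)\|_{\omega,\ul}$ and $\|E(t)u_0\|_{\omega,\ul}$ is at most $M$, then the other is at most $C(\omega,T,M)$.
\end{theorem}

\begin{proof}
Suppose first that $\|E(t)u_0\|_{\omega,\ul}\le M$. Fix $y=y_0(M)$, and allow all constants to depend on $M$. By \eqref{n2}, \eqref{source} and \eqref{ghbound}, we have $\|g\|_\omega+|h|\lesssim1$ uniformly in $x_0$. Choose $k_0$ for $u_0$ as in Lemma \ref{lax}(b). Then $L_{u(t)}+k_0\ge1$ by unitary equivalence, and \eqref{spectral} gives
\begin{equation}\label{Gbound}
\|\omega(L_{u(t)}+k_0)G\|\lesssim1.
\end{equation}
Multiplying \eqref{recover} by $\gamma(x-x_0)$, we see that for any even weight $\mu(\xi)$ with $\mu(0)\le1$,
\begin{equation}\label{recover2}
\|u(t)\|_{\mu,\ul}\lesssim\sup_{x_0}\big(|h|+\|G\|_\mu\big)\lesssim1+\sup_{x_0}\|G\|_\mu.
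\end{equation}

We cannot yet apply Lemma \ref{lax}(b) to $u(t)$, so we use a continuity argument in $k$. The function $k\mapsto k^{\sigma-1/2}n_k(u(t))$ is continuous and tends to zero. Let $k\ge k_0$ be the smallest value at which it is at most $\eps_0$. By Lemma \ref{lax}(a), the Heinz inequality and \eqref{Gbound},
$$\|(D+k)^{-\sigma}G\|\le2\|(L_{u(t)}+k)^{-\sigma}G\|\lesssim1,$$
with a constant independent of $k$. The weights $(k+|\xi|)^{-\sigma}$ have uniform constants, so \eqref{recover2} gives $n_k(u(t))\lesssim1$. Either $k=k_0$, or $\eps_0k^{1/2-\sigma}=n_k(u(t))$. In both cases $k\lesssim1$, and therefore $\|u(t)\|_{H^{-\sigma}_{\ul}}\lesssim1$.

Now suppose that $\|u(t)\|_{H^{q'}_{\ul}}\lesssim1$ for some $q'\in[-\sigma,q]$. Then Lemma \ref{lax}(b), \eqref{Gbound} and \eqref{recover2} give the same bound with $q'$ replaced by $\min(q,q'+1)$. After finitely many steps we reach $q'=q$. One more application gives $\|u(t)\|_{\omega,\ul}\lesssim1$.

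For the converse, suppose that $\|u(t)\|_{\omega,\ul}\le M$. This time $y\ge y_0(M)$ is a large parameter; constants depend on $M$ but not on $y$. We have $\|G\|_\omega\lesssim\|u(t)\|_{\omega/r}\lesssim1$. Lemma \ref{lax}(b) now applies at both times, so \eqref{spectral} gives $\|g\|_\omega\lesssim1$. By \eqref{geq}, \eqref{kbound} and \eqref{ghbound},
\begin{equation}\label{conv1}
\|g_0\|_\omega\le\|g\|_\omega+\|Kg\|_w\lesssim1+y^{\sigma-1/2}\cN(u_0).
\end{equation}
Let $v:=P_+E(t)u_0$. Since $P_+$ annihilates constants, \eqref{xstar} shows that
\begin{equation}\label{vfromg}
v=P_+\big((x-z)e^{itD^2}g_0\big).
\end{equation}
Hence $\|v\|_{\omega/r}\lesssim\|g_0\|_\omega$.

Put $\Sigma:=\sup_{x_0}\|v\|_{\omega/r}$, which is finite because $v\in H^\infty$. On the interval $|x-x_0-jy|\le y$ we have $\nu\sim\la j\ra^{\sigma-1}/|x-z-jy|$. Square summing over $j\in\Z$ gives $\|v\|_{\omega\nu}\lesssim\Sigma$, and so $\cN(u_0)\lesssim1+\Sigma$ by \eqref{n1}. Inserting this in \eqref{conv1} yields
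$$\Sigma\lesssim1+y^{\sigma-1/2}(1+\Sigma).$$
We fix $y$ large enough to absorb the last term. Then $\sup_{x_0}\cN(u_0)\lesssim1$, and \eqref{n2} completes the proof.
\end{proof}

\section{The Lipschitz bound, and weak limits}\label{sec:weak}

In this section we prove Theorem \ref{alldata}. The objects $w$, $\cN$, $g$, $h$ are now formed with $\omega=\la\xi\ra^{-\sigma}$. All data lie in a fixed bounded subset of $H^s_{\ul}$, and we choose $y_0$, and $k$ in Lemma \ref{lax}(b), uniformly for these data and their images under the $J_n$. Constants may depend on this bounded set. We call $t$ \emph{regular} for $u_0$ if $\cN_{t,z}(u_0)<\infty$; this does not depend on $z$. By \eqref{n3} almost every $t$ is regular, and by \eqref{n2} so is every $t$ with $E(t)u_0\in H^s_{\ul}$.

Let $t$ be regular for two data $u_0,\tilde u_0$, and let $y\ge y_0$. We have
$$g-\tilde g=(1+K)^{-1}\big(g_0-\tilde g_0-(K-\tilde K)\tilde g\big),$$
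and $K$, $g_0$, $h_0$ are linear in the data. So Proposition \ref{resolvent} gives
\begin{equation}\label{difference}
|h-\tilde h|\lesssim_y\big(1+\cN(u_0)+\cN(\tilde u_0)\big)\big(\cN(u_0-\tilde u_0)+\|(K-\tilde K)\tilde g\|_w\big).
\end{equation}
Suppose that $u_{0,n}\wto u_0$ in $H^s_{\ul}$. By \eqref{kbound}, \eqref{rellich} and dominated convergence, $K_n\to K$ strongly on $\cM_w$. Applying \eqref{difference} to the pair $u_{0,n},u_0$, we find that for $y\ge y_0$ and regular $t$,
\begin{equation}\label{hconv}
\cN_{t,z}(u_{0,n}-u_0)\to0\quad\Longrightarrow\quad h_n(t,z)\to h(t,z).
\end{equation}
Furthermore, $\cN_{t,z}(u_{0,n}-u_0)\to0$ in $L^2([-T,T])$ by \eqref{n3} and \eqref{rellich}. The quantity $\|(K_n-K)g\|_w$ is dominated by a multiple of $\cN_{t,z}(u_0)$, so it too tends to zero in $L^2([-T,T])$. Hence
\begin{equation}\label{hconv2}
\int_{-T}^T|h_n(t,z)-h(t,z)|\,dt\to0\qquad(y\ge y_0).
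\end{equation}

This controls only Poisson integrals at large height. To reach the real axis we use a one-sided bound. For an $H^\infty$ solution, any $y>0$, and $e:=(x-\bar z)^{-1}\in L^2_+$, direct calculation gives
\begin{equation}\label{berezin}
0\le\la(L_{u(t)}+k)e,e\ra=\frac\pi y\Big(k+\frac1{2y}-h(t,z)\Big).
\end{equation}
So $h(t,\cdot)$ belongs to the set $\cH$ of harmonic functions on the upper half-plane that obey $h\le k+\frac1{2y}$. For $h\in\cH$ and real $\varphi\in C_c^\infty$ we define
$$\la Bh,\varphi\ra:=\int(h-\partial_yh)(x+i)\,\varphi(x)\,dx-\int_0^1\!\!\int y\,h(x+iy)\,\varphi''(x)\,dx\,dy.$$
If $h$ is the Poisson integral of $v\in H^\infty$, then $Bh=v$ by Taylor's formula in $y$.

\begin{lemma}\label{harnack}
For $h\in\cH$ we have $|\la Bh,\varphi\ra|\lesssim_\varphi1+|h(iy_0)|$. If $h_n\in\cH$ converge at every point of a dense subset of $\{y>y_0\}$, then they converge locally uniformly to some $h\in\cH$, and $Bh_n\to Bh$ in the sense of distributions.
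\end{lemma}

\begin{proof}
For $\eta>0$ the function $k+\frac1{2\eta}-h(\cdot+i\eta)$ is non-negative and harmonic on the closed upper half-plane. By Harnack's inequality, the value of $h$ at one point therefore bounds $h$ on every compact set. This function also dominates the Poisson integral of its boundary values. Evaluating at $i(y_0-\eta)$, we get
$$\int|h(x+i\eta)|\,\la x\ra^{-2}\,dx\lesssim\eta^{-1}+|h(iy_0)|\qquad(0<\eta\le1).$$
These two facts give the bound on $Bh$. They also show that the $h_n$ form a normal family, whose limit is unique by analyticity. The convergence of $Bh_n$ follows by dominated convergence in $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alldata}]
Let $t$ be regular for $u_0$. Then $J_nu_0\wto u_0$ in $H^s_{\ul}$ and $\cN(J_nu_0-u_0)\to0$. By \eqref{hconv} and Lemma \ref{harnack}, $h(t,\cdot)$ extends to an element of $\cH$, and
$$S(t)J_nu_0\to Bh(t,\cdot)=:S(t)u_0.$$
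Being a limit of classical solutions, this is measurable in $t$ and independent of our choice of parameters. For $u_0\in H^\infty$ it is the classical solution. Local integrability in $t$ follows from Lemma \ref{harnack}, \eqref{source}, \eqref{ghbound} and \eqref{n3}.

For (ii), \eqref{hconv2} shows that every subsequence has a further subsequence along which, for almost every $t$, $h_n(t,\cdot)\to h(t,\cdot)$ on a countable dense subset of $\{y>y_0\}$. By Lemma \ref{harnack}, $\la S(t)u_{0,n},\varphi\ra\to\la S(t)u_0,\varphi\ra$ for such $t$. These functions are dominated by a multiple of $1+|h_n(t,iy_0)|$, which converges in $L^1([-T,T])$. So they converge in $L^1([-T,T])$ as well.

The function $h_0(t,z)$ is continuous in $t$. Thus \eqref{ghbound} and \eqref{n3} give
$$\int_{-1}^1|h(\tau t,z)-h(0,z)|\,dt\to0\quad\text{as }\tau\downarrow0\qquad(y\ge y_0).$$
The argument just given for (ii) then proves the limit in (i).

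Finally, \eqref{n2} with $\omega=\la\xi\ra^s$ and the uniform boundedness of $J_n$ show that $E(t)J_nu_0$ is bounded in $H^s_{\ul}$ if $E(t)u_0\in H^s_{\ul}$. The reverse implication follows by taking weak limits. So the last claim is a consequence of Theorem \ref{twosided}.
\end{proof}

We record two further consequences for a fixed time $t$ with $E(t)u_0\in H^s_{\ul}$. First, $S(t)J_nu_0\wto S(t)u_0$ in $H^s_{\ul}$, so $h(t,\cdot)$ is the Poisson integral of $S(t)u_0$. Second, suppose that $u_{0,n}\wto u_0$ in $H^s_{\ul}$ and that $E(t)u_{0,n}$ is bounded in $H^s_{\ul}$. Then $E(t)u_{0,n}\wto E(t)u_0$, so $\cN(u_{0,n}-u_0)\to0$ by \eqref{n1} and \eqref{rellich}. By \eqref{hconv} and Lemma \ref{harnack},
\begin{equation}\label{fixedtime}
h_n(t,\cdot)\to h(t,\cdot),\qquad S(t)u_{0,n}\to S(t)u_0\quad\text{in distributions.}
\end{equation}

\section{Conclusion of proof of Theorem \ref{main}}

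We begin with an embedding. For $0\le\beta\le1-\sigma$ and fixed $y$ we have $\nu+\nu^{(t)}\lesssim_y\la\xi\ra^\beta\la x-x_0\ra^{-\beta}$. So \eqref{n2} gives, for real $f$,
\begin{equation}\label{embed}
\|f\|_{Z^s_T}\lesssim\sup_{x_0}\|f\|_{\la\xi\ra^{s+\beta}\la x-x_0\ra^{-\beta}}.
\end{equation}
Taking $\beta$ slightly larger than $1/2$, we see that $H^q_{\ul}\subset Z^s$ for $q>s+\frac12$. In particular $C_b^\infty\subset Z^s$. Since $P_{>N}$ has order $(\la\xi\ra/N)^{s'-s}$, we also have $Z^{s'}\subset Z^s_0$ for $s'>s$.

Let $\omega$ be admissible and write $\|f\|_{Z^\omega_T}:=\sup_{|t|\le T}\|E(t)f\|_{\omega,\ul}$. By \eqref{n2}, the $J_n$ are uniformly bounded in this norm. Let $u_n(t):=S(t)J_nu_0$, where $\|u_0\|_{Z^\omega_{2T}}\le M$. Theorem \ref{apriori} bounds $\|u_n(t)\|_{\omega,\ul}$ for $|t|\le2T$. We now apply the \emph{converse} half of that theorem, with initial time $t$ and final time $t+\tau$. It bounds $\|E(\tau)u_n(t)\|_{\omega,\ul}$ for $|t|,|\tau|\le T$. Letting $n\to\infty$, we obtain
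\begin{equation}\label{persist2}
\sup_{|t|\le T}\|S(t)u_0\|_{Z^\omega_T}\le C(\omega,T,M).
\end{equation}

The case $\omega=\la\xi\ra^s$ is \eqref{persist}. Together with \eqref{fixedtime}, it gives the weak continuity of $S(t)$ on $Z^s$. Since $J_nu_0\wto u_0$ in $Z^s$, the extension is unique, and it inherits the group law and translation invariance from $H^\infty$.

For \eqref{lip}, fix $y=y_0$. By \eqref{difference}, \eqref{kbound}, \eqref{ghbound} and \eqref{n2},
$$\|e^{-y|D|}(S(t)u_0-S(t)\tilde u_0)\|_{L^\infty}=\sup_{x_0}|h-\tilde h|\lesssim_M\|u_0-\tilde u_0\|_{Z^s_T}.$$
The multiplier $\chi(\xi/N)e^{y|\xi|}$ is Lipschitz with compact support, so its kernel is integrable. This proves \eqref{lip}.

Now let $u_{0,n}\to u_0$ in $Z^s_0$, and let $f$ range over all $E(t)u_{0,n}$ and $E(t)u_0$ with $|t|\le2T$. Then $\|P_{>N}f\|_{H^s_{\ul}}\to0$ uniformly in $f$. Splitting $f=P_{\le N}f+P_{>N}f$, we have
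$$\sup_x\Big\|\frac{|\xi|\la\xi\ra^s}{(\xi^2+N_j^2)^{1/2}}Vf(x,\xi)\Big\|_{L^2_\xi}\lesssim\frac N{N_j}\|f\|_{H^s_{\ul}}+\|P_{>N}f\|_{H^s_{\ul}}.$$
So we can choose $N_j\ge2^j$, $j=1,2,\dots$, for which the left-hand side is at most $2^{-j}$ for all $f$. The envelope $c$ in \eqref{envelope} then tends to infinity, and the data are bounded in $Z^\omega_{2T}$ for $\omega=\la\xi\ra^sc$. Since $P_{>N}$ has order $c/c(N)$, \eqref{persist2} gives
$$\|P_{>N}S(t)u_{0,n}\|_{Z^s_T}+\|P_{>N}S(t)u_0\|_{Z^s_T}\le C/c(N),$$
uniformly in $n$ and $|t|\le T$. In particular $Z^s_0$ is invariant. For fixed $N$, the low frequency parts converge in $Z^s_T$ by \eqref{lip} and Bernstein's inequality. Hence $S(t)u_{0,n}\to S(t)u_0$ in $Z^s_T$, uniformly for $|t|\le T$.

If $u_0\in C_b^\infty$, the solutions $S(t)J_nu_0$ are bounded in every $C_b^j$ for $|t|\le T$, by Theorem \ref{twosided}. By the equation, so are their time derivatives. Thus $S(t)u_0$ is a classical solution, and it is continuous in time with values in $Z^s_0$. For general $u_0\in Z^s_0$ we have just seen that $S(t)P_{\le N}u_0\to S(t)u_0$ in $Z^s$, locally uniformly in time. This proves continuity in time. When $s=0$ the convergence takes place in $C([-T,T];L^2_{\ul})$, so we can pass to the limit in \eqref{bo}. This completes the proof of Theorem \ref{main}. \qed

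\begin{proof}[Proof of Corollary \ref{examples}]
It suffices to embed each space in $Z^s_0$. For (a), $E(t)$ is unitary and $P_{>N}\to0$ strongly. We proved (b) above. Case (c) follows from (a) and Sobolev embedding when $p\le2$. When $p>2$ we use \eqref{embed} with $\beta=-s$ and H\"older's inequality; the condition on $s$ is open, so the embedding is into $Z^s_0$.

By translation invariance, smooth periodic data give smooth periodic solutions. So our flow agrees with those of \cite{klv}, \cite{gkt} on smooth data, and by continuity on all of the spaces in (a).
\end{proof}

\section{Blow-up for a bounded chirp}

We now prove Theorem \ref{blowup}, taking $s=0$ and $T=2$ in the estimates. For $t\ne\pm1$,
$$e^{itD^2}e^{\pm ix^2/4}=(1\mp t)^{-1/2}e^{\pm ix^2/(4(1\mp t))},$$
with the appropriate branch of the square root. So $P_+E(t)u_0$ lies in $L^2_{\ul}$, and hence so does $E(t)u_0$. By Theorem \ref{alldata}, $u(t)\in L^2_{\ul}$. At $t=1$, on the other hand, $e^{iD^2}u_0$ is the sum of a bounded function and a non-zero multiple of the Dirac mass.

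Let $u_{0,n}:=\chi(x/n)u_0$, $z=iy_0$, and $\frac12\le t\le2$. The objects $G,g,g_0,K,h$ in the next two estimates refer to the $H^\infty$ solution $u_n$ with this datum, and the constants are independent of $n$ and $t$. We first claim that
\begin{equation}\label{coercive}
\|g\|_{H^{-1/2}}^2\lesssim1+|h(t,z)|.
\end{equation}
Let $\mathcal Q(f,f'):=\la(L_{u_n(t)}+k)f,f'\ra$, so that $\mathcal Q(f,f)\ge\|f\|^2$. Let $e=(x-\bar z)^{-1}$ as before, and let $b:=(x-z)/(x-\bar z)$, an inner function. For $f\in H^\infty_+$ we have
$$\la G,f\ra=\la u_n(t)e,bf\ra=\la(D+k)e,bf\ra-\mathcal Q(e,bf).$$
Since $|b|=1$ on the real line,
$$\mathcal Q(bf,bf)=\mathcal Q(f,f)+\int\bar b\,(Db)\,|f|^2\lesssim\mathcal Q(f,f).$$
By Cauchy-Schwarz and \eqref{berezin}, $|\la G,f\ra|^2\lesssim(1+|h|)\mathcal Q(f,f)$. By duality, $\|(L_{u_n(t)}+k)^{-1/2}G\|^2\lesssim1+|h|$. Now \eqref{coercive} follows from \eqref{spectral} and Lemma \ref{lax}(b), applied to the initial datum.

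Next we claim that $K$ is bounded on $H^{-1/2}$. We apply Lemma \ref{stft}(iii) with $w_2=\la\xi\ra^{-1/2}$ and $w_1=w_2/|\xi-a|$, where $a=(x-z)/2t$. Here $|a|\sim\la x\ra$, and
$$\Lambda(x,\zeta)\lesssim\int\Big(1+\frac{\la\zeta\ra}{\la\xi\ra}\Big)\frac{d\xi}{|\xi-a|^2}\lesssim1+\frac{\la\zeta\ra}{\la x\ra}.$$
For our data $|Vu_{0,n}(x,\zeta)|\lesssim\sum_\pm\la\zeta\pm x/2\ra^{-2}$. Hence $\int|Vu_{0,n}|^2\Lambda\,d\zeta\lesssim1$, which proves the claim.

From \eqref{geq}, \eqref{vfromg} and \eqref{coercive} we conclude that
$$\|P_+e^{itD^2}u_{0,n}\|^2_{\la\xi\ra^{-1/2}/r}\lesssim\|g_0\|^2_{H^{-1/2}}\lesssim1+|h_n(t,z)|.$$
For $t\ne1$ the sequence $E(t)u_{0,n}$ is bounded in $L^2_{\ul}$, by \eqref{n2}. So \eqref{fixedtime} and Fatou's lemma give the same inequality for $u_0$ and the Poisson integral $h$ of $u(t)$.

Now let $t\to1$. The windowed transform of $P_+$ applied to the Dirac mass tends to $\gamma(x)$ in modulus as $\xi\to+\infty$, and $\int\la\xi\ra^{-1}d\xi=\infty$. Hence $\|P_+e^{iD^2}u_0\|_{\la\xi\ra^{-1/2}/r}=\infty$. By Fatou's lemma again, $|h(t,iy_0)|\to\infty$. Since $k+1-h(t,\cdot)$ is non-negative and harmonic in $\{y>\frac12\}$, Harnack's inequality forces $h(t,i)\to-\infty$. As $\pi h(t,i)=\int u(t,x)(1+x^2)^{-1}dx$, the theorem follows. \qed

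\section{Remarks}

As in \cite{tao} and \cite{klv}, uniqueness here means uniqueness among limits of smooth solutions. For $s<0$ the product $u^2$ need not be a distribution, and we make no claim about uniqueness among arbitrary weak solutions. Our topology on $H^s(\R)$ is weaker than its norm topology, so Corollary \ref{examples} extends the flow of \cite{klv} but does not reprove its continuity in $H^s(\R)$.

The estimate \eqref{lip} is weaker in kind than the $L^2$ Lipschitz bound of \cite{tao}, since its constant grows with $N$. We have not determined whether the flow on $Z^s$ is Lipschitz in a uniformly local Sobolev norm of finite order. Nor have we addressed regularity in the phase variables for quasi-periodic data, which is treated in \cite{wang}.

The condition $\sigma<1/2$ enters in Lemma \ref{lax}, in \eqref{key}, and through the square integrability of $\nu$. It would be interesting to know whether logarithmic weights give a version of Theorem \ref{main} in a uniformly local analogue of the space of \cite{gt}. Data that grow at infinity seem to require a further idea, since the Lax operator need not then be bounded below.

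\begin{thebibliography}{99}

\bibitem{abfs} L. Abdelouhab, J. Bona, M. Felland, J.-C. Saut, \emph{Nonlocal models for nonlinear, dispersive waves}, Phys. D \textbf{40} (1989), 360--392.

\bibitem{benjamin} T. B. Benjamin, \emph{Internal waves of permanent form in fluids of great depth}, J. Fluid Mech. \textbf{29} (1967), 559--592.

\bibitem{bpss} J. Bona, G. Ponce, J.-C. Saut, C. Sparber, \emph{Dispersive blow up for nonlinear Schr\"odinger equations revisited}, arXiv:1309.5023.

\bibitem{bp} N. Burq, F. Planchon, \emph{On well-posedness for the Benjamin-Ono equation}, Math. Ann. \textbf{340} (2008), 497--542.

\bibitem{chen} X. Chen, \emph{Explicit formula for the Benjamin-Ono equation with square integrable and real valued initial data and applications to the zero dispersion limit}, arXiv:2402.12898.

\bibitem{gerard} P. G\'erard, \emph{An explicit formula for the Benjamin-Ono equation}, Tunisian J. Math. \textbf{5} (2023), 593--603; numbering as in arXiv:2212.03139.

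\bibitem{gkt} P. G\'erard, T. Kappeler, P. Topalov, \emph{Sharp well-posedness results of the Benjamin-Ono equation in $H^s(\mathbb T,\R)$ and qualitative properties of its solutions}, Acta Math. \textbf{231} (2023), 31--88.

\bibitem{gt} P. G\'erard, P. Topalov, \emph{On the low regularity phase space of the Benjamin-Ono equation}, EMS Surv. Math. Sci. \textbf{12} (2025), 185--214.

\bibitem{grochenig} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, Boston, 2001.

\bibitem{ik} A. Ionescu, C. Kenig, \emph{Global well-posedness of the Benjamin-Ono equation in low-regularity spaces}, J. Amer. Math. Soc. \textbf{20} (2007), 753--798.

\bibitem{jockel} N. J\"ockel, \emph{Local well-posedness of the Benjamin-Ono equation for a class of bounded initial data}, arXiv:2402.01464.

\bibitem{klv} R. Killip, T. Laurens, M. Vi\c{s}an, \emph{Sharp well-posedness for the Benjamin-Ono equation}, Invent. Math. \textbf{236} (2024), 999--1054.

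\bibitem{schippa} R. Schippa, \emph{Low-regularity well-posedness for dispersive equations with derivative nonlinearity and quasi-periodic initial data}, arXiv:2608.09470.

\bibitem{tao} T. Tao, \emph{Global well-posedness of the Benjamin-Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. \textbf{1} (2004), 27--49.

\bibitem{wang} Y. Wang, \emph{Global well-posedness of the Benjamin-Ono equation with non-decaying initial data}, arXiv:2612.39474.

\bibitem{zhao} J. Zhao, \emph{Local well-posedness for dispersive equations with bounded data}, arXiv:2409.04706.

\end{thebibliography}

\end{document}
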